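\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newcommand{\BQ}{\mathbb Q}\newcommand{\BZ}{\mathbb Z}\newcommand{\BF}{\mathbb F}
\newcommand{\CK}{\mathcal K}\newcommand{\CL}{\mathcal L}\newcommand{\CP}{\mathcal P}
\newcommand{\CS}{\mathcal S}\newcommand{\CX}{\mathcal X}
\newcommand{\fc}{\mathfrak c}\newcommand{\fm}{\mathfrak m}
\DeclareMathOperator{\Sel}{Sel}\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\rad}{rad}\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\ord}{ord}\DeclareMathOperator{\inv}{inv}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title{Quadratic twists of elliptic curves by products of primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
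For every elliptic curve over $\BQ$ and every $k\geq1$, we show that each of the $2^\infty$-Selmer coranks $0$ and $1$ occurs for a positive proportion of the quadratic twists with exactly $k$ prime factors. We also construct an infinite set of primes all of whose products, multiplied by one fixed prime discriminant, give twists of the chosen corank. If the $2$-adic Galois representation is surjective, there is an infinite set of primes all of whose non-empty products give corank at most $1$, however large the rank of the curve may be. By the recent $2$-converse theorem, the same statements hold for the analytic rank.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Throughout, $E$ is an elliptic curve over $\BQ$ of conductor $C$, and $E^{(M)}$ is its twist by $\BQ(\sqrt M)$. For an elliptic curve $A/\BQ$, let $r_{an}(A)$ be the order of $L(A,s)$ at $s=1$, and let $r_2(A)$ be the $\BZ_2$-corank of $\Sel_{2^\infty}(A)$. Monsky \cite{Mon} proved that $(-1)^{r_2(A)}$ is the root number of $A$. Smith \cite{Sm2}, \cite{Sm3} proved that $r_2(E^{(M)})\leq1$ for almost all $M$. Goldfeld's conjecture then follows from the $2$-converse theorem of the preprint \cite{OAI}, which asserts that, for every $A/\BQ$,
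\begin{equation}\label{conv}
r_2(A)\leq1\quad\Longrightarrow\quad r_{an}(A)=r_2(A).
\end{equation}
See \cite{BT} for a separate treatment of corank zero.

These theorems say nothing about discriminants with a fixed number of prime factors, which have density zero. Coates, Li, Tian and Zhai \cite[Theorem 1.1]{CLTZ} found infinitely many $M$ with exactly $k$ prime factors and $r_{an}(E^{(M)})=1$ for each $k\geq1$, and with $r_{an}(E^{(M)})=0$ for each $k\geq2$. They assume that the modular parametrization does not send the cusp $[0]$ into $2E(\BQ)$, and that there is a good supersingular prime $q_1\equiv1\bmod4$ modulo which $C$ is a square. These hypotheses force $L(E,1)\neq0$ and $E(\BQ)[2^\infty]\cong\BZ/2\BZ$. Shu and Zhai \cite{SZ} weakened the second of them, and Kriz and Li \cite{KL} treated prime twists of certain other curves. For general $E$, Hoffstein and Luo \cite{HL} obtained non-vanishing twists with a bounded, but unspecified, number of prime factors. We remove both hypotheses, and replace infinitude by the true order of magnitude.

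\begin{thm}\label{A}
Let $E$ be any elliptic curve over $\BQ$, let $r\in\{0,1\}$, and let $k\geq1$. For large $X$, the number of fundamental discriminants $M$ with $|M|\leq X$, having exactly $k$ prime factors, and satisfying $r_2(E^{(M)})=r_{an}(E^{(M)})=r$, is
$$\gg\frac{X(\log\log X)^{k-1}}{\log X}.$$
This remains true if we prescribe the sign of $M$, and require finitely many given primes to be split or inert in $\BQ(\sqrt M)$, in any way compatible with the root number $(-1)^r$.
\end{thm}

\noindent The implied constant depends on $E$, $k$ and the local conditions. By Landau's theorem, these $M$ form a positive proportion of all discriminants with $k$ prime factors. Taking $k=1$ and using the Gross--Zagier formula, we see that Birch's lemma extends to every $E$ with $r_{an}(E)\leq1$: the Heegner point over $\BQ(\sqrt{-p})$ has infinite order for a set of primes $p$ of positive density.

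The twists in \cite[Theorem 2.5]{CLTZ} are made of a fixed factor and of primes drawn from a set which depends on $k$. We show that, for every curve, one set of primes serves for all $k$ and both ranks. Put $p^*=(-1)^{(p-1)/2}p$.

\begin{thm}\label{B}
For any elliptic curve $E/\BQ$ there are odd primes $p_0,p_1$, and an infinite set $S$ of other primes, such that
$$r_2(E^{(p_r^*R)})=r_{an}(E^{(p_r^*R)})=r\qquad(r=0,1)$$
for every product $R\geq1$ of distinct primes in $S$. If $E(\BQ)[2]=0$, we can take $S$ of positive density.
\end{thm}

\noindent When $E(\BQ)[2]=0$, Ono \cite{Ono} proved a result of this kind in rank zero, with an unspecified discriminant in place of $p_0^*$, and with an even number of primes in $R$. Our last and deepest result dispenses with the fixed factor.

\begin{thm}\label{C}
Assume that the Galois representation on the $2$-adic Tate module of $E$ has image $\mathrm{GL}_2(\BZ_2)$. Let $(-1)^r$, with $r\in\{0,1\}$, be the root number of $E$. Then there is an infinite set $S$ of primes such that $r_2(E^{(M)})=r_{an}(E^{(M)})=r$ for every product $M>1$ of distinct primes in $S$.
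\end{thm}

\noindent The hypothesis holds for almost all elliptic curves (see \cite{DD} for a criterion), and nothing is assumed about the rank of $E$. When $r=0$, it follows that the rank of $E$ does not grow in the infinite extension $\BQ(\sqrt p:p\in S)$. The closest earlier results are the finite families, generated by products of auxiliary primes, which are built in \cite{OAI} and \cite{BT} on the way to \eqref{conv}. When $r_2(E)\geq2$, the twists in our family cannot all be handled by a descent of bounded depth, as we explain at the end of section 5.

What we prove in each theorem is that $r_2\leq1$. Monsky's theorem then gives the stated value of $r_2$. The preprint \cite{OAI} is used only to pass from $r_2$ to $r_{an}$, through \eqref{conv}.

Two natural statements remain unproved here. One expects $r_{an}(E^{(M)})\leq1$ for almost all $M$ with $k$ prime factors, for each fixed $k$, whereas we obtain a positive proportion. One also expects Theorem \ref{C} to hold for every $E$.

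\section{Second descents for prime twists}

In this section we find prime twists on which the Cassels--Tate pairing is as non-degenerate as parity allows. Fix a finite set $\Sigma$ of places containing $\infty$ and the primes dividing $2C$. Let $G$ be the Galois group of the maximal extension of $\BQ$ unramified outside $\Sigma$, and let $\Phi$ be the intersection of the kernels of its quadratic characters. Below, $d$ and $d'$ denote fundamental discriminants prime to $\Sigma$. The {\it type} of $d$ is its class in $\prod_{v\in\Sigma}\BQ_v^\times/\BQ_v^{\times2}$. It determines the root number of $E^{(d)}$, and both signs occur, because $-C$ is not a square. By quadratic reciprocity, to give the type of $p^*$ is to give the coset of $\Phi$ containing a Frobenius element at $p$. We fix one type, with coset $\fc$.

We identify $\mu_2$ with $\BF_2$, and write quadratic characters $\chi_d$ additively. Cup products are formed with the Weil pairing $e$, and $\partial$ is the coboundary. Local Kummer images are their own orthogonal complements under the Tate pairing. We use Poitou--Tate duality in the following form \cite[Theorem 2.3.4]{MR1}, \cite[I.4.10]{Mil}. If $\mathcal F\subset\mathcal G$ are two systems of local conditions on a finite Galois module, then the image of the $\mathcal G$-Selmer group in $\bigoplus_v\mathcal G_v/\mathcal F_v$ is the annihilator of the Selmer group for the conditions dual to $\mathcal F$.

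Put $t=\dim E(\BQ)[2]$, and let $N\subset G$ be the subgroup acting trivially on $E[2]$. Let $V\subset H^1(G,E[2])$ consist of the classes which lie in the Kummer image of $E^{(d)}$ at every $v\in\Sigma$, for $d$ of our type. Every subgroup of $\mathrm{GL}_2(\BF_2)$ has trivial $H^1$ with coefficients in $\BF_2^2$, so $V$ embeds in $\Hom(N,E[2])$. Choose a cocycle in each class of $V$. For $a,b\in V$, all local invariants of $a\cup b$ vanish. Since $H^2(G,\mu_2)$ embeds in the Brauer group of $\BQ$, we can write $a\cup b=\partial\gamma_{ab}$ with $\gamma_{ab}:G\to\BF_2$ continuous. For $F\in G$, put
$$W_F=\{a\in V:a(F)=(F-1)\xi_a\text{ for some }\xi_a\in E[2]\},$$
and, for $a,b\in W_F$, put $[a,b]_F=\gamma_{ab}(F)+e(\xi_a,b(F))$.

Fix a finite Galois extension $L/\BQ$, unramified outside $\Sigma$, which contains $\BQ(E[4])$ and the fixed field of $\Phi$, and through which all the chosen cochains factor. We take $L$ large enough to serve for every curve isogenous to $E$. Until the end of section 3, Frobenius elements are taken in $L$.

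Write $\langle\ ,\ \rangle_d$ for the Cassels--Tate pairing on $\Sel_2(E^{(d)})$. Formulae of the following kind are due to Smith \cite{Sm1}, Harpaz and Morgan; see \cite[\S3]{Mor}.

\begin{lem}\label{var}
Let $d,d'$ be of our type, and let $a,b\in V$ be locally trivial at all primes dividing $dd'$. Then $\langle a,b\rangle_d+\langle a,b\rangle_{d'}=\sum_q[a,b]_{\mathrm{Frob}_q}$, where $q$ runs over the primes dividing exactly one of $d,d'$.
\end{lem}

\begin{proof}
We use the definition in \cite[\S12.2]{PS}. Lift $a$ to a cochain $\tilde a$ with values in $E^{(d)}[4]$, and write $\partial\tilde a\cup b=\partial\epsilon$, where $\epsilon$ has values in $\overline\BQ^\times$. At each place $v$, lift $a$ to a cocycle $a_v$ with values in $E^{(d)}[4]$ whose class is in the Kummer image. Then
$$\langle a,b\rangle_d=\sum_v\inv_v\big((\tilde a-a_v)\cup b-\epsilon\big).$$
Put $\chi=\chi_{dd'}$. Twisting the Galois action by $\chi$ adds $\chi\cup a$ to $\partial\tilde a$. For $d'$ we may therefore use $\tilde a$, $\epsilon+\chi\cup\gamma_{ab}$, and suitable local lifts $a'_v$. The local terms differ by the invariant of $(a_v-a_v')\cup b+\chi\cup\gamma_{ab}$.

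If $v\in\Sigma$, then $\chi$ is locally trivial, and we take $a_v'=a_v$. If $v\notin\Sigma$ and $v\nmid dd'$, the cocycle is unramified and has invariant $0$. If $v\mid dd'$, then locally $a=\partial\xi_a$, and we take for $a_v,a_v'$ the coboundaries, for the two actions, of one lift of $\xi_a$. The cocycle becomes $\chi\cup(\xi_a\cup b+\gamma_{ab})$. The second factor is an unramified character, with value $[a,b]_{\mathrm{Frob}_v}$ at Frobenius. The invariant is this value if $\chi$ is ramified at $v$, and is $0$ otherwise.
\end{proof}

Let $F\in\fc$, and let $p$ be a prime with Frobenius $F$. By the lemma, the restriction of $\langle\ ,\ \rangle_{p^*}$ to $W_F$ is an alternating form $B_F$ which is independent of $p$. If $\sigma\in N$, then $\sigma^2\in\Phi$, every $a\in V$ vanishes at $\sigma^2$, and $\gamma_{ab}(\sigma^2F)=\gamma_{ab}(F)+e(a(\sigma),b(\sigma))$. Hence
\begin{equation}\label{move}
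W_{\sigma^2F}=W_F,\qquad B_{\sigma^2F}=B_F+\omega_\sigma,\qquad\text{where }\omega_\sigma(a,b)=e(a(\sigma),b(\sigma)).
\end{equation}

Suppose next that $p\mid d$. Inertia at $p$ acts on $E^{(d)}[2^\infty]$ through $\pm1$, non-trivially. So the Kummer image at $p$ consists of the classes of the points $P\in E[2]^F$, and the class of $P$ takes the value $P$ on a generator of tame inertia. In particular, this image is complementary to the unramified subgroup, and is dual to it. If $d$ is of our type, and $V$ is locally trivial at the other primes dividing $d$, global reciprocity shows that $\res_p\Sel_2(E^{(d)})$ is orthogonal to $\res_pV$. Therefore
\begin{equation}\label{res}
t\leq\dim\res_p\Sel_2(E^{(d)})\leq\dim E[2]^F-\dim V/W_F,
\end{equation}
the lower bound coming from the rational $2$-torsion. We call $F$ {\it saturated} if the two bounds agree.

Write $\CS(E)=\Sel_{2^\infty}(E^{(p^*)})$. Then $\CS(E)[2]$ is the quotient of $\Sel_2(E^{(p^*)})$ by the classes of the rational $2$-torsion points, and the kernel of $\res_p$ on $\Sel_2(E^{(p^*)})$ is $W_F$. Thus $W_F$ embeds in $\CS(E)[2]$, with codimension at most the difference of the bounds in \eqref{res}.

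\begin{thm}\label{prime}
After replacing $E$ by an isogenous curve, we can find $F\in\fc$ such that either
\begin{enumerate}
\item $F$ is saturated and the radical of $B_F$ has dimension at most $1$, or
\item $t=0$, $V=0$, and $F$ acts non-trivially on $E[2]$.
\end{enumerate}
\end{thm}

We need two more lemmas. If $X$ is a subspace of a finite alternating space $(W,B)$ over $\BF_2$, let $i(X)$ be the largest dimension of an isotropic subspace of $X$, and put
$$\delta_W(X)=\dim\rad(B|_X)-\dim W/X=2i(X)-\dim W.$$
Adjoining one vector to $X$ increases $\delta_W(X)$ by $0$ or $2$.

\begin{lem}\label{lin}
Let $W\subset\Hom(N,E[2])$ be a finite subspace with an alternating form $B$. For a line $\ell\subset E[2]$, put $W^\ell=\{a\in W:a(N)\subset\ell\}$. If $\delta_W(W^\ell)\leq1$ for every $\ell$, then some form $B+\omega_{\sigma_1}+\dots+\omega_{\sigma_n}$, with $\sigma_i\in N$, has radical of dimension at most $1$.
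\end{lem}

\begin{proof}
The $\omega_\sigma$ vanish on each $W^\ell$, so adding them preserves the hypothesis. We may thus assume that the radical $Z$ of $B$ has the least possible dimension. Suppose that $\dim Z\geq2$.

No evaluation map $Z\to E[2]$, $a\mapsto a(\sigma)$, is surjective, since the radical of $B+\omega_\sigma$ would then be its kernel. So these maps form a linear space of maps of rank at most $1$. Two non-zero ones with different images have the same kernel, as their sum has rank at most $1$. If two different non-zero images occurred, all the non-zero maps would therefore share one non-zero kernel, which is absurd. Hence $Z\subset X=W^\ell$ for some $\ell$. This argument applies to every form which attains the minimum.

Choose coordinates on $E[2]$, the second of which vanishes on $\ell$, and write $a(\sigma)=(\alpha_\sigma(a),\beta_\sigma(a))$. Then $\omega_\sigma=\alpha_\sigma\wedge\beta_\sigma$. The homomorphism $\sigma\mapsto\beta_\sigma$ maps $N$ onto the annihilator of $X$. Since $Z\subset X$, this annihilator is $\{B(w,\cdot):w\in X^\perp\}$. Moreover
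$$\dim X^\perp=\dim W/X+\dim Z>\dim\rad(B|_X),$$
so $X^\perp\not\subset X$. The conditions $\beta_\sigma\in B(X\cap X^\perp,\cdot)$ and $\alpha_\sigma|_Z=0$ thus define two proper subgroups of $N$. Take $\sigma$ outside both. Then $\beta_\sigma=B(w,\cdot)$ with $w\notin X$, and we can add an element of $Z$ to $w$ so that $\alpha_\sigma(w)=1$.

If $u$ is in the radical of $B+\omega_\sigma$, pairing with $Z$ gives $\beta_\sigma(u)=0$, and then $u+\alpha_\sigma(u)w\in Z$. It follows that this radical is $(Z\cap\ker\alpha_\sigma)\oplus\BF_2w$. It again has the least dimension. But it contains both $w\notin W^\ell$ and a non-zero element of $W^\ell$, so it lies in no $W^{\ell'}$. This is a contradiction.
\end{proof}

To meet the hypothesis of Lemma \ref{lin} we move in the isogeny class, as Smith does for a related purpose in \cite{Sm3}. For a rational $2$-isogeny $\phi:E\to E'$, put $\delta(\phi)=\delta_{\CS(E)[2]}(\CS(E)[\phi])$, computed with the Cassels--Tate pairing.

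\begin{lem}\label{iso}
We have $\delta(\phi)+\delta(\hat\phi)=0$.
\end{lem}

\begin{proof}
By Cassels \cite{Cas}, the kernel of the pairing on $\CS(E)$ is the maximal divisible subgroup, and $\phi,\hat\phi$ are adjoint. Both are surjective on the divisible subgroups. So the orthogonal complement of $\CS(E')[\hat\phi]$ is $\phi\CS(E)$, and the radical of the pairing on $\CS(E')[\hat\phi]$ is $\phi(\CS(E)[2])\cong\CS(E)[2]/\CS(E)[\phi]$. Now interchange $\phi$ and $\hat\phi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{prime}]
By \eqref{move} and Lemma \ref{lin}, conclusion (1) follows once we find a saturated $F\in\fc$ with
\begin{equation}\label{goal}
\delta_{W_F}(W_F^\ell)\leq1\quad\text{for all }\ell.
\end{equation}
Only rational lines matter here, because $a(N)$ is stable under $G$.

Suppose first that $t=0$. If some $F\in\fc$ has order $3$ on $E[2]$, it is saturated. Otherwise every $F\in\fc$ has order $2$ on $E[2]$, since $\Phi$ acts through the group of order $3$. If $V=0$, we have (2). If $0\neq a\in V$, then $a(N\cap\Phi)=E[2]$, because $E[2]$ is irreducible and $G$ acts trivially on $N/(N\cap\Phi)$. So we can choose $F$ with $a\notin W_F$, and this $F$ is saturated.

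From now on $t>0$. When $t=1$, we use the following notation. Let $\ell=\{0,P\}$ be the rational line, and let $\psi$ be the character with kernel $N$. Let $y(a)$ be the character $a\bmod\ell$, and put $V^0=V\cap\ker y$. The cocycles in $V^0$ are quadratic characters with values in $\ell$, determined modulo $\psi$. We have $a(N)\subset\ell$ if and only if $y(a)\in\{0,\psi\}$. For $\tau\notin N$, we have $a(\tau^2)=y(a)(\tau)P$. Such $\tau$ generate $G$, so
\begin{equation}\label{phi}
a(\Phi)\neq0\quad\text{for all }a\in V\setminus V^0.
\end{equation}

We first find a curve in the class with a saturated $F$. By \eqref{res}, $F$ is saturated if $t=2$, or if $t=1$ and either $F\notin N$ or $W_F\neq V$. So we may assume that $\phi:E\to E'$ is a $2$-isogeny, that $t=1$ for both curves, and that $F$ is saturated for neither. The group $V$ attached to $E'$ is then locally trivial at $p$. By duality, there is a class $a'\in H^1(\BQ,E'[2])$, satisfying the conditions at $\Sigma$ and unramified outside $\Sigma\cup\{p\}$, whose value on a generator of tame inertia at $p$ is not in $\ker\hat\phi$. Let $\theta$ be the Kummer class of $P\in E^{(p^*)}(\BQ)$. Then $\theta+\hat\phi a'$ is unramified at $p$, and so lies in $V$. Its image under $y$ is $y(\theta)$, which is the non-trivial character of $\BQ(E'[2])$. By \eqref{phi}, we can change $F$ in $\fc$ so that $W_F\neq V$, as required.

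Keep $F$ and $p$ fixed, and start from this curve. As long as the current curve has a $2$-isogeny with $\delta(\phi)\geq2$, pass to its target. By Lemma \ref{iso} we never retrace a step. The composite isogenies are therefore cyclic, and the process stops, because rational cyclic isogenies have bounded degree. Call the final curve $E$. All its $2$-isogenies have $\delta(\phi)\leq1$. Moreover, either $F$ is saturated, or $t=1$ and $\delta(\phi)\leq-2$.

If $t=2$, then $W_F=\CS(E)[2]$, and $W_F^\ell\subset\CS(E)[\phi]$ for $\ker\phi=\ell$. This proves \eqref{goal}. So let $t=1$, and put $W^0=W_F\cap V^0\subset\CS(E)[\phi]$. If $F\notin N$, then $y(a)(F)=0\neq\psi(F)$ for $a\in W_F$. Hence $W_F^\ell=W^0$, and \eqref{goal} holds again.

We are left with the case $\fc\subset N$. Then $W^0$ and $B_F|_{W^0}$ are independent of $F\in\fc$, because $a$, $b$ and $\gamma_{ab}$ are characters when $a,b\in V^0$. Put
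$$\mu=2i(W^0)-\dim V+1,$$
so that $\mu=\delta_{W_F}(W^0)$ for every saturated $F\in\fc$. We claim that $\mu\leq1$ and $V\neq W^0$. This is clear if our present $F$ is saturated. If it is not, then $V=W_F$ has codimension at most $1$ in $\CS(E)[2]$, so $\mu-2\leq\delta(\phi)\leq-2$. Thus $\mu\leq0$, which also excludes $V=W^0$.

Suppose that $W^0=V^0$. Choose $a\in V\setminus V^0$, with $y(a)=\psi$ if possible, and use \eqref{phi} to choose $F\in\fc$ with $a(F)\neq0$. Then $F$ is saturated and $W_F^\ell=W^0$, which gives \eqref{goal}.

Suppose finally that $W^0\neq V^0$. Every $F\in\fc$ is then saturated, and $V=W_F+V^0$. We are done if $W_F^\ell=W^0$ or $\mu<0$. Otherwise $W_F^\ell=W^0\oplus\BF_2a$ with $y(a)=\psi$, and
$$\dim\rad(B_F|_{W^0})\geq\dim W_F/W^0=\dim y(V)>\dim y(V)/\BF_2\psi.$$
So some $b$ in this radical is a character not belonging to $y(V)$. Take $\sigma\in G$ killed by $y(V)$ but not by $b$; note that $\sigma\in N$. Take $\tau\notin N$, and put $g=\tau\sigma\tau^{-1}\sigma^{-1}\in\Phi$. For $v\in V$ we have $v(g)=(\tau-1)v(\sigma)=0$, whence $W_{gF}=W_F$. Since $\partial\gamma_{ab}=\psi\cup b$, we have
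$$\gamma_{ab}(gF)+\gamma_{ab}(F)=\gamma_{ab}(g)=\gamma_{ab}(\tau\sigma)+\gamma_{ab}(\sigma\tau)=1.$$
Replacing $F$ by $gF$ if necessary, we get $B_F(a,b)=1$. The radical on $W_F^\ell$ then has dimension one less than that on $W^0$, so $\delta_{W_F}(W_F^\ell)=\mu\leq1$.
\end{proof}

\section{Twists with a prescribed number of prime factors}

We now adjoin further primes without disturbing the descent, and deduce Theorems \ref{A} and \ref{B}. Since $r_2$ is an isogeny invariant, we take $E$ and $F$ as in Theorem \ref{prime}. The primes used when $t=0$ are of the kind used in \cite{MR3}. When $t>0$, the condition relative to $p$ resembles the inertness condition in \cite{CLTZ}.

\begin{prop}\label{star}
Let $p\notin\Sigma$ have Frobenius $F$, and let $R=q_1\cdots q_n$ be a product of $n\geq0$ distinct primes outside $\Sigma\cup\{p\}$. If $t=0$, assume that each $\mathrm{Frob}_{q_i}$ has odd order and acts non-trivially on $E[2]$. If $t>0$, assume that each $q_i$ splits completely in $L$, that $(\frac p{q_i})=-1$, and that $(\frac{q_j}{q_i})=1$ for $j\neq i$. Then $d=p^*R$ is of our type, and $r_2(E^{(d)})\leq1$.
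\end{prop}

\begin{proof}
Each $\mathrm{Frob}_{q_i}$ has odd order. So $q_i$ is a square at every place of $\Sigma$, and $V$ is locally trivial at $q_i$. Also $[a,b]_{\mathrm{Frob}_{q_i}}=0$, since $\gamma_{ab}+\xi_a\cup b$ is a character of the decomposition group in $L$.

We claim that the kernel of $\res_p$ on $\Sel_2(E^{(d)})$ is $W_F$. It suffices to show that a class $a$ in this kernel is unramified at each $q_i$. If $t=0$, then $H^1(\BQ_{q_i},E[2])=0$. If $t>0$, the Kummer image at $q_i$ is $\chi_d\cdot E[2]$, because $q_i$ splits in $\BQ(E[4])$. A quadratic character unramified outside $\Sigma$ and $R$ restricts at $q_i$ to $0$ or $\chi_{q_i}$. It never restricts to $\chi_d$, because $d/q_i$ is not a square modulo $q_i$. Applying this to $a$ modulo a rational line $\{0,P\}$, we see that this character is trivial at every $q_i$. Hence $a=a_0+\chi_{R'}P$, with $R'\mid R$ and $a_0\in V$. Since $a_0$ is trivial at $q_i$, the same remark applies to $\chi_{R'}$, and gives $R'=1$. This proves the claim.

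In case (2) of Theorem \ref{prime}, \eqref{res} now gives $\dim\Sel_2(E^{(d)})\leq1$. In case (1), it gives $\Sel_{2^\infty}(E^{(d)})[2]=W_F$, and the pairing on this group is $B_F$ by Lemma \ref{var}. The $2$-torsion of the divisible subgroup lies in the radical, so $r_2(E^{(d)})\leq1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Apply Theorem \ref{prime} to two types with root numbers $+1$ and $-1$, using one field $L$ for both, and choose corresponding primes $p_0,p_1$. If $t=0$, let $S$ consist of all the other primes allowed in Proposition \ref{star}. If $t>0$, choose $q_1,q_2,\ldots$ successively, so that $q_n$ splits completely in $L(\sqrt{q_1},\ldots,\sqrt{q_{n-1}})$ and $(\frac{p_0}{q_n})=(\frac{p_1}{q_n})=-1$. Chebotarev's theorem permits this, since $p_0,p_1$ and the $q_i$ are distinct and unramified in $L$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Enlarge $\Sigma$ to contain the given primes, and choose a type with the given local behaviour and root number. Put $n=\lfloor\log_2X\rfloor-k$. Take integers $n_i\in[n^{(2i-1)/2k},n^{i/k}]$ for $i<k$, and put $n_k=n-\sum_{i<k}n_i$ and $U_i=2^{n_i}$. We count the tuples $(q_1,\ldots,q_{k-1},p)$ allowed in Proposition \ref{star} whose $i$-th entry lies in $(U_i,2U_i]$. They give distinct discriminants of absolute value at most $X$.

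By Chebotarev's theorem, $\gg2^n/(n_1\cdots n_k)$ tuples satisfy the conditions in $L$. If $t>0$, detect the remaining conditions by factors $(1\pm(\frac{q'}q))/2$, and expand. In each non-constant term, fix all the primes except a pair $q<q'$ whose symbol occurs. Their ranges $(U,2U]$ and $(U',2U']$ satisfy $U'\geq U^3$ for large $X$. For $|\alpha_q|,|\beta_{q'}|\leq1$, Cauchy's inequality and periodicity give
$$\Big|\sum_{q,q'}\alpha_q\beta_{q'}\Big(\frac{q'}q\Big)\Big|^2\leq U'\sum_{U'<h\leq2U'}\Big|\sum_q\alpha_q\Big(\frac hq\Big)\Big|^2\ll U'(UU'+U^4)\ll UU'^2.$$
So these terms contribute $O(2^nU_1^{-1/2})$, which is negligible. Summing over $n_1,\ldots,n_{k-1}$, we obtain $\gg2^n(\log n)^{k-1}/n$ discriminants.
\end{proof}

\section{Selmer matrices over group rings}

For the rest of the paper, $E$ satisfies the hypothesis of Theorem \ref{C}. We take the trivial type, so that $V=\Sel_2(E)$, and put $m=\dim V$. Let $\CP$ be the set of primes outside $\Sigma$ whose Frobenius lies in $\Phi$ and has order $3$ on $E[2]$. These primes are squares at all places of $\Sigma$, so twisting by them preserves the root number. At such a prime, all the local cohomology of $E[2]$ vanishes. We identify a finite subset of $\CP$ with its product, and write $\Alt_m$ for the alternating $m\times m$ matrices. Our goal in this section is the following description of many Selmer groups at once.

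\begin{thm}\label{model}
There are an infinite set $\CX\subset\CP$, and matrices $c(I)\in\Alt_m(\BZ_2)$ indexed by its finite subsets, with the following properties.
\begin{enumerate}
\item For each finite $R\subset\CX$, the matrix $\Theta(R)=\sum_{I\subset R}2^{|I|}c(I)$ has corank $r_2(E^{(R)})$.
\item For each finite $D\subset\CX$, and each family $(\omega_I)_{I\subset D}$ in $\Alt_m(\BF_2)$, there is $p\in\CX\setminus D$ with $c(I\cup\{p\})\equiv\omega_I\bmod2$ for all $I\subset D$.
\end{enumerate}
\end{thm}

\noindent The use of skew matrices and of auxiliary primes follows Mazur and Rubin \cite{MR1}, \cite{MR2}. The congruences implicit in (1) are algebraic counterparts of those in Zhao's method \cite[\S4]{CLTZ}, and in \cite{KN}, \cite{OAI}, \cite{BT}. Property (2) plays the part of Smith's governing expansions \cite{Sm2}.

For finite $D\subset\CP$, put $\Lambda_D=\BZ_2[g_q:q\in D]/(g_q^2-1)$. Let a Galois element $\sigma$ act on it as multiplication by $\prod g_q^{\chi_q(\sigma)}$. Let $A$ be $\Lambda_D/2^n$, or a quotient of it obtained by setting some $g_q$ equal to $\pm1$. Thus $A$ is a group ring over $\BZ/2^n$. It is local, with maximal ideal $\fm$, and $A[\fm]\cong\BF_2$. The Weil pairing makes $T_A=T_2(E)\otimes A$ self-dual. Its composition factors are all $E[2]$, so it has no local cohomology at primes of $\CP$.

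Fix a basis $e_1,e_2$ of $T_2(E)$, and use $e(e_1,e_2)$ to identify $\BZ_2(1)$ with $\BZ_2$ as a group. A {\it Kolyvagin prime} of level $(D,n)$ is a prime $\lambda\notin\Sigma\cup D$, split in $\BQ_D=\BQ(\sqrt q:q\in D)$, together with a Frobenius element $F_\lambda$ which acts on $E[2^{n+1}]$ by $e_1\mapsto e_1$, $e_2\mapsto e_1+e_2$. Then $\lambda\equiv1\bmod2^{n+1}$. Let $\tau_\lambda$ generate tame inertia. We have $H^1(\BQ_\lambda,T_A)\cong A^2$, with coordinates defined by
$$u_\lambda(a)=e(a(F_\lambda),e_1),\qquad a(\tau_\lambda)=u'_\lambda(a)e_1.$$
The kernel of $u'_\lambda$ is the unramified subgroup, and the kernel of $u_\lambda$ comes from $H^1(\BQ_\lambda,Ae_1)$. Both are isotropic. So, for a suitable choice of $\tau_\lambda$, the Tate pairing is $u_\lambda(a)u'_\lambda(b)+u'_\lambda(a)u_\lambda(b)$. A {\it frame} is an ordered set $\Pi$ of $m$ Kolyvagin primes for which $u_\Pi=(u_\lambda):V\to\BF_2^m$ is an isomorphism.

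\begin{lem}\label{frame}
Frames of every level exist, and can be chosen to avoid any finite set of primes. Let $\Pi$ be a frame, and let $\Pi'$ be a disjoint finite set of Kolyvagin primes. Let $\CL\subset H^1(\BQ,T_A)$ consist of the classes which are unramified outside $\Sigma\cup\Pi\cup\Pi'$, and lie in the $A$-span of the Kummer image at each $v\in\Sigma$. Then $(u_\Pi,u'_{\Pi'}):\CL\to A^{m+|\Pi'|}$ is an isomorphism.
\end{lem}

\begin{proof}
For the first assertion, by Chebotarev's theorem it suffices to show that $a\in V$ is zero if $e(a(\sigma),e_1)=0$ for all $\sigma$ with the prescribed image in $\Gal(\BQ_D(E[2^{n+1}])/\BQ)$. Since $E[2]$ is irreducible, such an $a$ is inflated from this group, which is $\mathrm{GL}_2(\BZ/2^{n+1})\times\Gal(\BQ_D/\BQ)$. It is trivial on the subgroup generated by $\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$, hence also on the conjugate subgroup generated by $\left(\begin{smallmatrix}1&0\\1&1\end{smallmatrix}\right)$. Its values at these two matrices thus lie in $\BF_2e_1$ and $\BF_2e_2$ respectively, and the four coboundaries account for all such pairs. So $a$ is trivial on the normal subgroup $\mathrm{SL}_2(\BZ/2^{n+1})$. This subgroup has no invariants on $E[2]$, whence $a=0$.

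The kernel of $(u_\Pi,u'_{\Pi'})$ is the Selmer group for a self-dual system of local conditions. By duality, it is enough to prove that it vanishes. No subquotient of a power of $T_A$ has non-zero invariants, so $H^1(\BQ,T_A)[\fm]=H^1(\BQ,T_A[\fm])=H^1(\BQ,E[2])$. Each local condition pulls back to the corresponding condition for $E[2]$. For $v\in\Sigma$, this is because the Kummer image is the kernel of the map to $H^1(\BQ_v,E)$. We may therefore assume that $A=\BF_2$. If $a$ is in the kernel, reciprocity gives $u'_\Pi(a)\cdot u_\Pi(b)=0$ for all $b\in V$. Hence $u'_\Pi(a)=0$, so $a\in V$, and $a=0$.
\end{proof}

Take $\Pi'$ empty, and define the matrix $\Theta_\Pi$ by $u'_\Pi=\Theta_\Pi u_\Pi$ on $\CL$. It is compatible with passage to the quotients considered above, and its entries lie in $\fm$. Reciprocity shows that it is skew-symmetric. As the construction also works modulo $2^{n+1}$, it is alternating modulo $2^n$. If we set $g_q=-1$ for $q\in R\subset D$, and $g_q=1$ otherwise, its kernel becomes $\Sel_{2^n}(E^{(R)})$.

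Let $\Gamma(A)$ be the group of automorphisms
$$(u,u')\longmapsto(Q^{-1}u+YQ^{\top}u',\,Q^{\top}u'),\qquad Q\in\mathrm{GL}_m(A),\quad Y\in\Alt_m(A),$$
of $A^m\oplus A^m$. Through their graphs, it acts on the alternating matrices with entries in $\fm$, by
$$\Theta\longmapsto\Theta_1(1+Y\Theta_1)^{-1},\qquad\Theta_1=Q^{\top}\Theta Q.$$
Define $\Gamma(\Lambda_D)$ similarly; it maps onto $\Gamma(A)$.

The orbit of $\Theta_\Pi$ is independent of the frame. To see this, it suffices to compare disjoint frames $\Pi,\Pi'$. By Lemma \ref{frame} and reciprocity, we have on $\CL$
$$u'_\Pi=\Theta_\Pi u_\Pi-H^{\top}u'_{\Pi'},\qquad u_{\Pi'}=Hu_\Pi+Yu'_{\Pi'},$$
where $Y$ is alternating, as before. The matrix $H$ is invertible, since modulo $\fm$ it compares two systems of coordinates on $V$. Putting $u'_\Pi=0$, we find that $\Theta_{\Pi'}$ is the transform of $\Theta_\Pi$ given by $Q=H^{-1}$ and $Y$.

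Call $\Theta\in\Alt_m(\Lambda_D)$ a {\it Selmer matrix} for $D$ if it lies in this orbit modulo $2^n$ for every $n$. By compactness, every matrix in the orbit modulo $2^n$ lifts to a Selmer matrix, and the Selmer matrices form a single $\Gamma(\Lambda_D)$-orbit. The specialization of a Selmer matrix at $R\subset D$ has corank $r_2(E^{(R)})$.

\begin{lem}\label{deriv}
Let $\Pi=(\lambda_1,\ldots,\lambda_m)$ be a frame of level $(D,n)$, with $n\geq2$ and with matrix $\Theta$. Let $\Omega\in\Alt_m(\Lambda_D/2)$. There is $p\in\CP\setminus D$ such that $\Pi$ is a frame of level $(D\cup\{p\},n)$, and such that its matrix at that level, after conjugation by a diagonal matrix with entries in $\{1,g_p\}$, is congruent to $\Theta+(1-g_p)\Omega$ modulo $2$.
\end{lem}

\begin{proof}
Put $\Sigma'=\Sigma\cup D\cup\Pi$, and let $G'$ be the Galois group of the maximal extension unramified outside $\Sigma'$. Put $\bar T=E[2]\otimes\Lambda_D/2$. Choose cocycles $a_1,\ldots,a_m$ with values in $\bar T$, representing the basis of $\CL$ dual to $u_\Pi$. Let $z_i$ be a $2$-cocycle of $G'$, with values in $\BF_2$, whose invariants are non-zero exactly at $\lambda_i$ and $\infty$. For $i<j$, the cocycle $a_j\cup a_i$ has invariant $\Theta_{ij}$ at $\lambda_i$ and $\lambda_j$, and $0$ elsewhere. So we can write
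\begin{equation}\label{gam}
a_j\cup a_i+\Theta_{ij}(z_i+z_j)=\partial\gamma_{ij}.
\end{equation}
Let $F\in G'$ have order $3$ on $E[2]$ and be killed by all quadratic characters. Take $p\notin\Sigma'$ with Frobenius $F$ in a finite quotient through which all these data factor. Then $p\in\CP$, and $\chi_p$ is locally trivial at $\Sigma'$. So $\Pi$ is a frame at the new level, with matrix $\Theta+(1-g_p)\Omega'$, say. We claim that, modulo $2$,
\begin{equation}\label{form}
\Omega'_{ij}=\gamma_{ij}(F)+e(\xi_j,a_i(F))+\Theta_{ij}(\kappa_i+\kappa_j),\qquad\xi_j=(F-1)^{-1}a_j(F),
\end{equation}
for some $\kappa_1,\ldots,\kappa_m\in\BF_2$.

To prove this, compare the dual bases modulo $4$ for $g_p=1$ and $g_p=-1$, represented by cocycles lifting the $a_j$. The two lifts of $a_j$ differ by $2\eta_j$, where $\eta_j$ is a cochain with values in $\bar T$ and $\partial\eta_j=\chi_p\cup a_j$. At each place of $\Sigma'$, $\eta_j$ is a cocycle. It satisfies the Kummer condition at $\Sigma$, and it has $u_{\lambda_i}(\eta_j)=0$ and $u'_{\lambda_i}(\eta_j)=\Omega'_{ij}$.

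We work with the Galois group unramified outside $\Sigma'\cup\{p\}$. Its $H^3$ with coefficients in $\BF_2$ restricts injectively to the real place \cite[I.4.10]{Mil}. So $\chi_p\cup z_i=\partial\epsilon_i$ for some cochain $\epsilon_i$ with values in $\BF_2$. By \eqref{gam},
$$w=\eta_j\cup a_i+\chi_p\cup\gamma_{ij}+\Theta_{ij}(\epsilon_i+\epsilon_j)$$
is a cocycle. The sum of its invariants over $\Sigma'$ is $\Omega'_{ij}+\Theta_{ij}\sum_{v\in\Sigma'}\inv_v(\epsilon_i+\epsilon_j)$. Locally at $p$, we have $a_j=\partial\xi_j$, and $\eta_j+\chi_p\cup\xi_j$ is a cocycle, hence a coboundary. Also $z_i=\partial\zeta_i$ with $\zeta_i$ unramified. Thus $w$ is cohomologous at $p$ to
$$\chi_p\cup\big(\xi_j\cup a_i+\gamma_{ij}+\Theta_{ij}(\zeta_i+\zeta_j)\big)+\Theta_{ij}\big((\epsilon_i+\chi_p\cup\zeta_i)+(\epsilon_j+\chi_p\cup\zeta_j)\big).$$
The first bracket is an unramified character, and contributes its value at Frobenius. Each $\epsilon_i+\chi_p\cup\zeta_i$ is a cocycle. Reciprocity now gives \eqref{form}.

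Let $\sigma\in G'$ act trivially on $\bar T$, and replace $F$ by $\sigma^2F$. The values $a_i(F)$ are unchanged. By \eqref{gam}, $\gamma_{ij}(F)$ changes by
$$e(a_j(\sigma),a_i(\sigma))+\Theta_{ij}(\kappa_i'+\kappa'_j),\qquad\kappa'_i=z_i(\sigma,\sigma)+z_i(\sigma^2,F).$$
The vectors $(a_i(\sigma))_i$ form a submodule of $\bar T^m$ for $\Delta=\mathrm{GL}_2(\BF_2)\times\Gal(\BQ_D/\BQ)$, and hence a $\Lambda_D$-submodule. Modulo $\fm$ the $a_i$ form a basis of $V$. We have $H^1(\Delta,E[2])=0$, because a normal subgroup of order $3$ has no invariants. As $E[2]$ is absolutely irreducible, our submodule maps onto $E[2]^m$. By Nakayama's lemma it is all of $\bar T^m$. So the matrices $(e(a_j(\sigma),a_i(\sigma)))$ generate $\Alt_m(\Lambda_D/2)$ as a group.

We can therefore choose $F$ so that $\Omega'_{ij}=\Omega_{ij}+\Theta_{ij}(\kappa_i+\kappa_j)$ for some $\kappa_i\in\BF_2$. Conjugation by $\mathrm{diag}(g_p^{\kappa_i})$ removes the last term.
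\end{proof}

\begin{proof}[Proof of Theorem \ref{model}]
Let $\Theta$ be a Selmer matrix for $D$, and let $\Omega\in\Alt_m(\Lambda_D/2)$. We first show that, for some $p$, there is a Selmer matrix $\Theta+(1-g_p)\Omega'$ for $D\cup\{p\}$, with $\Omega'\in\Alt_m(\Lambda_D)$ lifting $\Omega$.

Let $\Gamma_1\subset\Gamma(\Lambda_D)$ be the kernel of reduction modulo $2$. The Selmer matrices for $D$ fall into finitely many compact $\Gamma_1$-orbits. So, for some $n\geq2$, all those congruent to $\Theta$ modulo $2^n$ lie in $\Gamma_1\Theta$. Take a frame $\Pi$ of level $(D,n)$, and $g\in\Gamma(\Lambda_D)$ with $g\Theta_\Pi\equiv\Theta\bmod2^n$. Modulo $2$, $g$ maps the alternating matrices of the form $\Theta_\Pi+(1-g_p)Y$ bijectively onto those of the form $\Theta+(1-g_p)Y$, by a rule independent of $p$. Lemma \ref{deriv} therefore provides $p$, and a Selmer matrix for $D\cup\{p\}$, which is congruent to $\Theta+(1-g_p)\Omega$ modulo $2$, and whose value at $g_p=1$ is congruent to $\Theta$ modulo $2^n$. An element of $\Gamma_1$ makes this value equal to $\Theta$, as required.

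Now start with $D=\emptyset$, and adjoin primes one at a time in this way. Let $c(I)$ be the coefficient of $\prod_{q\in I}(1-g_q)$, which does not change at later steps. Then (1) holds. Any one requirement in (2) is met by taking $\Omega=\sum_I\omega_I\prod_{q\in I}(1-g_q)$ at a later step. Each step creates only finitely many new requirements, so we can meet them all in turn.
\end{proof}

\section{Infinite sets of primes}

We deduce Theorem \ref{C} from Theorem \ref{model}, by proving the following result. We may assume that $m\geq2$.

\begin{thm}\label{ramsey}
There is an infinite set $S\subset\CX$ such that $\Theta(R)$ has corank at most $1$ for every finite non-empty $R\subset S$.
\end{thm}

The difficulty is that we control the $c(I)$ only modulo $2$, while their higher digits may depend on our choices. The next lemma, of Ramsey type, arranges the dependence in a triangular way. Let $\mathcal Z$ be the compact metrizable space of all functions from the finite subsets of $\CX$ to $\Alt_m(\BZ_2)$, and put $\bar{\mathcal Z}=\mathcal Z/2\mathcal Z$. Below, $a_j(I)$ should be thought of as a possible limit of $c(I\cup\{p_1,\ldots,p_j\})$ as the $p_i$ tend to infinity.

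\begin{lem}\label{top}
There are non-empty closed sets $\CK_j\subset\{c\}\times\mathcal Z^j$, for $j\geq0$, whose elements we write as $a=(a_0,\ldots,a_j)$, such that:
\begin{enumerate}
\item the map $a\mapsto((a_0,\ldots,a_j),\,a_{j+1}\bmod2)$ sends $\CK_{j+1}$ onto $\CK_j\times\bar{\mathcal Z}$;
\item given $a\in\CK_{j+1}$, a finite $D\subset\CX$, and $n\geq1$, there are $p\in\CX\setminus D$ and $b\in\CK_j$ with
$$b_i(I)\equiv a_i(I),\qquad b_i(I\cup\{p\})\equiv a_{i+1}(I)\pmod{2^n}$$
for all $I\subset D$ and $0\leq i\leq j$.
\end{enumerate}
\end{lem}

\begin{proof}
We start with $\CK_0=\{c\}$. We also require $\CK_j$ to be minimal among the closed sets mapping onto $\bar{\mathcal Z}^j$ under $\pi(a)=(a_1,\ldots,a_j)\bmod2$. Suppose that $\CK_0,\ldots,\CK_j$ have been constructed. By minimality, every non-empty open subset of $\CK_j$ contains the full preimage of a non-empty open subset of $\bar{\mathcal Z}^j$. Applying this repeatedly, with compact open sets of diameter tending to $0$, we see that the points of $\CK_j$ which are alone in their fibres are dense.

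Let $\CK'$ be the closed set of points of $\CK_j\times\mathcal Z$ which have property (2). We claim that it maps onto $\CK_j\times\bar{\mathcal Z}$. By compactness, it suffices to lift $(a,f)$ when $a$ is alone in its fibre. Let $D_n$ be finite sets increasing to $\CX$. If $j=0$, Theorem \ref{model}(2) gives $p_n\notin D_n$ with $c(I\cup\{p_n\})\equiv f(I)\bmod2$ for $I\subset D_n$, and we put $b^{(n)}=c$. If $j\geq1$, apply (2) to $a$, $D_n$ and $n$, obtaining $p_n$ and $b^{(n)}\in\CK_{j-1}$. Then use (1) to extend $b^{(n)}$ to a point of $\CK_j$ with
$$b^{(n)}_j(I)\equiv a_j(I),\qquad b^{(n)}_j(I\cup\{p_n\})\equiv f(I)\pmod2\qquad(I\subset D_n).$$
Now $\pi(b^{(n)})\to\pi(a)$, and so $b^{(n)}\to a$. In both cases, let $a_{j+1}$ be a limit point of the functions $I\mapsto b_j^{(n)}(I\cup\{p_n\})$. Then $(a,a_{j+1})\in\CK'$ lifts $(a,f)$, proving the claim.

By compactness and Zorn's lemma, there is a minimal closed subset $\CK_{j+1}$ of $\CK'$ mapping onto $\bar{\mathcal Z}^{j+1}$. Its image in $\CK_j\times\bar{\mathcal Z}$ is closed, and contains $(a,f)$ whenever $a$ is alone in its fibre. This proves (1).
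\end{proof}

Call a matrix in $\Alt_m(\BZ_2)$ {\it $j$-regular} if at least $m-1$ of its elementary divisors divide $2^j$. This property depends only on the matrix modulo $2^{j+1}$. It implies $j'$-regularity for $j'\geq j$, and that the corank is at most $1$. Writing an alternating matrix $\Theta$ in $2\times2$ block diagonal form, and adding $2^j$ times the standard block to each block divisible by $2^{j+1}$, we see that
\begin{equation}\label{reg}
\Theta+2^j\omega\ \text{ is $j$-regular for some }\omega\in\Alt_m(\BF_2).
\end{equation}
For $a\in\CK_J$, a finite set $R$, and $k\geq0$, put
$$\Psi_R^a(k)=\sum_{I\subset R}\sum_{j=0}^J2^{|I|+j}\binom kja_j(I).$$
This is the value of $\Theta$ which $a$ predicts after $k$ further primes are adjoined to $R$. In particular $\Psi_R^a(0)=\Theta(R)$. We say that $a\in\CK_J$ {\it protects} a finite set $D$ if $\Psi^a_R(k)$ is $J$-regular for all $R\subset D$ and $1\leq k\leq2J$.

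\begin{lem}\label{start}
For arbitrarily large $J$, some $a\in\CK_J$ protects the empty set.
\end{lem}

\begin{proof}
By Lemma \ref{top}(1) and \eqref{reg}, we can choose $a_1,a_2,\ldots$ successively so that $\Psi(k)=\sum_j2^j\binom kja_j(\emptyset)$ is $k$-regular for every $k\geq1$. For $k_0=1,2$, the coefficients of the polynomial $2^j\binom{k_0+2z}j$ lie in $2^{\lfloor j/2\rfloor}\BZ_2$. So the entries of $\Psi(k_0+2z)$ are power series in $z$ whose coefficients tend to $0$. Some minor of size $m-1$ is non-zero at $z=0$, and by Weierstrass preparation it is a polynomial times a unit. Hence there are $\rho_1,\ldots,\rho_h\in\overline\BQ_2$ and $\varepsilon>0$ with the following property. If $J$ is large and $\Psi(k)$ is not $J$-regular, then $\ord_2(k-\rho_i)\geq\varepsilon J$ for some $i$.

If $(a_0,\ldots,a_J)$ does not protect $\emptyset$, there is such a $k$ in $(J,2J]$. Suppose that this happens for all of $J=J_0,2J_0,\ldots,2^hJ_0$. Two of the resulting integers are close to the same $\rho_i$. Their difference is non-zero, is at most $2^{h+1}J_0$ in absolute value, and has $2$-adic valuation at least $\varepsilon J_0$. This is impossible for large $J_0$.
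\end{proof}

Put $l(k)=\lfloor\log_2k\rfloor+1$ and $\varepsilon_k=(1-2^{-m^2})^{\lfloor k/4l(k)\rfloor}$. The series $\sum\varepsilon_k$ converges.

\begin{lem}\label{step}
Suppose that $a\in\CK_J$ protects $D$, where $J\geq1$ and $2^{|D|}\sum_{k>2J}\varepsilon_k<1$. Then, for every $J'\geq4J$, there are $p\in\CX\setminus D$ and $b\in\CK_{J'}$ such that $b$ protects $D\cup\{p\}$, and $\Theta(R\cup\{p\})$ has corank at most $1$ for all $R\subset D$.
\end{lem}

\begin{proof}
Extend $a$ at random to a point of $\CK_{J'+1}$, one coordinate at a time. By Lemma \ref{top}(1), we can make each new $a_j(\emptyset)\bmod2$ uniformly distributed, whatever the earlier choices were. The matrices $\Psi_R^a(k)$ with $k\leq2J$ remain $J$-regular.

Fix $R\subset D$ and $2J<k\leq2J'+1$. Put $\nu(j)=j+\ord_2\binom kj$ for $j\leq k$. By Kummer's theorem, $j\leq\nu(j)<j+l(k)$. The interval $(J,\min(k,J')]$ contains $\lfloor k/4l(k)\rfloor$ disjoint blocks of $l(k)$ consecutive integers. For a block beginning at $i$, let $j$ be the largest integer at which $\nu$ attains its minimum on $[i,k]$. Then $j$ and $\nu(j)$ lie in the block, and $\nu(j')>\nu(j)$ for $j<j'\leq k$. So, modulo $2^{\nu(j)+1}$, the matrix $\Psi_R^a(k)$ is the sum of $2^{\nu(j)}a_j(\emptyset)$ and a term determined by $a_0,\ldots,a_{j-1}$. By \eqref{reg}, the choice of $a_j$ makes it $\nu(j)$-regular with conditional probability at least $2^{-m^2}$, and later choices cannot spoil this.

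The probability that $\Psi_R^a(k)$ is not $J'$-regular is therefore at most $\varepsilon_k$. By our hypothesis, we can fix an extension for which $\Psi_R^a(k)$ is $J'$-regular for all $R\subset D$ and $1\leq k\leq2J'+1$.

Take $p$ and $b$ from Lemma \ref{top}(2), with $n=J'+1$. For $R\subset D$ and $k\geq0$, Pascal's identity gives
$$\Psi^b_R(k)\equiv\Psi^a_R(k),\qquad\Psi^b_{R\cup\{p\}}(k)\equiv\Psi^a_R(k+1)\pmod{2^{J'+1}}.$$
Thus $b$ protects $D\cup\{p\}$. Taking $k=0$ shows that $\Theta(R\cup\{p\})$ is $J'$-regular.
\end{proof}

\begin{proof}[Proof of Theorems \ref{ramsey} and \ref{C}]
Begin with Lemma \ref{start}, for a sufficiently large $J$. Apply Lemma \ref{step} repeatedly, each time taking $J'$ so large that its hypothesis holds at the next step. The primes obtained form the set $S$ of Theorem \ref{ramsey}. By Theorem \ref{model}(1), every non-empty product $M$ of them has $r_2(E^{(M)})\leq1$. Since $E^{(M)}$ and $E$ have the same root number, Theorem \ref{C} follows from Monsky's theorem and \eqref{conv}.
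\end{proof}

Finally, we justify the remark about bounded descents made in the Introduction. By Ramsey's theorem, $S$ contains a set $R$ of $2^n$ primes such that, for $I\subset R$, the class of $c(I)$ modulo $2^n$ depends only on $|I|$. Since $2^n$ divides $2^j\binom{2^n}j$ for $j\geq1$, we get $\Theta(R)\equiv\Theta(\emptyset)\bmod2^n$, and so $\Sel_{2^n}(E^{(R)})\cong\Sel_{2^n}(E)$. Thus, if $r_2(E)\geq2$, the finite parts of the $2^\infty$-Selmer groups in our family have unbounded exponent.

\begin{thebibliography}{99}

\bibitem{BT} A. Burungale and Y. Tian, {\em A rank-zero $2$-converse to the Gross--Zagier and Kolyvagin theorem}, arXiv:2611.11566.

\bibitem{Cas} J. W. S. Cassels, {\em Arithmetic on curves of genus $1$, IV and VIII}, J. reine angew. Math. 211 (1962), 95--112, and 217 (1965), 180--199.

\bibitem{CLTZ} J. Coates, Y. Li, Y. Tian and S. Zhai, {\em Quadratic twists of elliptic curves}, Proc. London Math. Soc. 110 (2015), 357--394.

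\bibitem{DD} T. Dokchitser and V. Dokchitser, {\em Surjectivity of mod $2^n$ representations of elliptic curves}, Math. Z. 272 (2012), 961--964.

\bibitem{HL} J. Hoffstein and W. Luo, {\em Nonvanishing of $L$-series and the combinatorial sieve}, Math. Res. Lett. 4 (1997), 435--444.

\bibitem{KL} D. Kriz and C. Li, {\em Prime twists of elliptic curves}, arXiv:1710.00294.

\bibitem{KN} D. Kriz and A. C. Nordentoft, {\em Horizontal $p$-adic $L$-functions}, arXiv:2310.20678.

\bibitem{MR1} B. Mazur and K. Rubin, {\em Kolyvagin systems}, Mem. Amer. Math. Soc. 168 (2004), no. 799.

\bibitem{MR2} B. Mazur and K. Rubin, {\em Organizing the arithmetic of elliptic curves}, Adv. Math. 198 (2005), 504--546.

\bibitem{MR3} B. Mazur and K. Rubin, {\em Ranks of twists of elliptic curves and Hilbert's tenth problem}, Invent. Math. 181 (2010), 541--575.

\bibitem{Mil} J. S. Milne, {\em Arithmetic duality theorems}, second edition, 2006.

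\bibitem{Mon} P. Monsky, {\em Generalizing the Birch--Stephens theorem. I. Modular curves}, Math. Z. 221 (1996), 415--420.

\bibitem{Mor} A. Morgan, {\em Hasse principle for Kummer varieties in the case of generic $2$-torsion}, arXiv:2309.02374.

\bibitem{Ono} K. Ono, {\em Nonvanishing of quadratic twists of modular $L$-functions and applications for elliptic curves}, J. reine angew. Math. 533 (2001), 81--97.

\bibitem{OAI} OpenAI, {\em Goldfeld's analytic density conjecture and the $2$-converse for elliptic curves}, preprint, September 2026, github.com/openai/math.

\bibitem{PS} B. Poonen and M. Stoll, {\em The Cassels--Tate pairing on polarized abelian varieties}, Ann. of Math. 150 (1999), 1109--1149.

\bibitem{SZ} J. Shu and S. Zhai, {\em Generalized Birch lemma and the $2$-part of the Birch and Swinnerton-Dyer conjecture for certain elliptic curves}, arXiv:2102.11808.

\bibitem{Sm1} A. Smith, {\em Governing fields and statistics for $4$-Selmer groups and $8$-class groups}, arXiv:1607.07860.

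\bibitem{Sm2} A. Smith, {\em $2^\infty$-Selmer groups, $2^\infty$-class groups, and Goldfeld's conjecture}, arXiv:1702.02325.

\bibitem{Sm3} A. Smith, {\em The Birch and Swinnerton-Dyer conjecture implies Goldfeld's conjecture}, arXiv:2503.17619.

\end{thebibliography}
\end{document}
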